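\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\be}{\mathbf{e}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Analytic scattering rigidity with conjugate points]{Scattering rigidity for analytic metrics and magnetic fields without conditions on conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how much of a compact real-analytic magnetic system $(M,\p M,g,\Omega)$ can be read from its scattering relation. Among non-trapping systems, the scattering data and at most $\dim H_1(M,\p M;\R)$ travel times determine the system, whatever its conjugate points. This number is optimal in every even dimension, so non-trapping analytic magnetic systems need not be scattering rigid. When $\Omega=0$ no travel time is needed, and trapped geodesics can be allowed. In particular, an analytic Riemannian manifold that is non-trapping, or has strictly convex boundary, is determined by its scattering data among all analytic Riemannian manifolds.
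\end{abstract}

\maketitle

\section{Introduction and the results proved}

\subsection{Magnetic systems and their scattering data}
Throughout, $M$ is a compact connected manifold of dimension $n\geq 2$ with nonempty boundary. A Riemannian metric $g$ and a closed $2$-form $\Omega$ make it a \emph{magnetic system}, which we call \emph{Riemannian} if $\Omega=0$. Its \emph{magnetic geodesics} are the unit speed solutions of
\[
\nabla_{\gamma'}\gamma'=Y\gamma',\qquad \langle Yv,w\rangle_g=\Omega(v,w).
\]
They define a flow $\Phi^t$, with generator $X$, on the unit sphere bundle $\pi:SM\to M$. Let $\lambda_v=\langle v,d\pi\,\cdot\,\rangle_g$ be the Liouville form. The flow preserves the Liouville measure and the $2$-form $\omega=\pi^*\Omega-d\lambda$, whose kernel is spanned by $X$.

The system is \emph{analytic} if $M$, $\p M$, $g$ and $\Omega$ are real-analytic up to the boundary. It then extends to an open manifold $M'=M\cup V$, where the normal exponential map identifies $V$ with $\p M\times(-\epsilon,\epsilon)$. The second coordinate $r$ is the signed distance to $\p M$, positive in the interior of $M$. We put $\dot r=Xr$ and $N=\p SM$, and we write $N_+$, $N_0$, $N_-$ for the parts of $N$ where $\dot r$ is positive, zero and negative.

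\begin{definition}
A {\bf local equivalence} is a diffeomorphism between open subsets of $M_1'$ and $M_2'$ that pulls $(g_2,\Omega_2)$ back to $(g_1,\Omega_1)$. Two systems with the same boundary $\p M$ are {\bf equivalent} if some diffeomorphism $M_1\to M_2$ does this and fixes $\p M$ pointwise.
\end{definition}

Let $\iota$ be the inclusion of $\p M$. If $\iota^*g_1=\iota^*g_2$, the identity map in boundary normal coordinates is an analytic diffeomorphism
\[
\phi_0:V_1\to V_2,
\]
and we use its differential to identify the two copies of $N$.

\begin{definition}
The {\bf scattering relation} $\Sigma\subset N\times N$ consists of the pairs $(v,\Phi^tv)$, $t\geq0$, for which the orbit from $v$ to $\Phi^tv$ stays in $SM$. The {\bf scattering data} are $(\p M,\iota^*g,\iota^*\Omega,\Sigma)$.
\end{definition}

As in \cite{HV,GGJ}, vectors tangent to the boundary are included in $\Sigma$. A vector $v\in SM$ \emph{escapes} if $\Phi^tv\notin SM$ for some $t>0$. The system is \emph{non-trapping} if every magnetic geodesic leaves $M$ in both time directions. A \emph{chord} is a magnetic geodesic segment in $M$ that meets $\p M$ at its two ends, transversally, and nowhere else. Its length $\ell$ is its \emph{travel time}. If two systems have the same scattering data, then their chords have the same initial and final vectors (\S\ref{contacts}). Each chord therefore has two travel times, $\ell_1$ and $\ell_2$.

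\subsection{Earlier work}
The scattering rigidity problem, and the lens rigidity problem in which $\ell$ is also given, grew out of Michel's boundary rigidity problem \cite{Mi}. For smooth metrics, lens rigidity is known for simple surfaces \cite{PU} and, when $n\geq3$, under a convex foliation condition \cite{SUV}. Simple magnetic systems are treated in \cite{DPSU}. The scattering data determine the travel times on simple surfaces \cite{W} and on generic non-trapping surfaces without conjugate points \cite{CW}. In the presence of trapped geodesics even lens rigidity can fail \cite{C,CK}.

In the analytic category, Vargo \cite{V} proved lens rigidity for non-trapping metrics under a non-conjugacy condition taken from the boundary determination theorem of Stefanov and Uhlmann \cite{SU}. The same condition appears in the recent Lorentzian results of Yi and Zhang \cite{YZ}. Herreros and Vargo \cite{HV} added a magnetic field and removed the travel times. They proved that two non-trapping analytic systems with the same scattering data are equivalent under two further hypotheses. Their condition $\hat A$ is the non-conjugacy condition just mentioned. Their condition $\hat B$, imposed on both systems, implies that on a dense set of chords no point is conjugate of order $n-1$ to the final point. They asked whether $\hat B$ is needed.

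For analytic metrics with trapping, the strongest result known to us is due to Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ}. Using analytic microlocal analysis, they proved scattering rigidity when both manifolds have strictly convex boundary, hyperbolic trapped set and no conjugate points.

\subsection{The results}
Condition $\hat A$ turns out to be superfluous. What remains of $\hat B$ concerns the following notion.

\begin{definition}
A magnetic geodesic segment $\gamma:[0,T]\to M$, $T>0$, is a {\bf period} if there are a local equivalence $f$ of $M'$ with itself and a smooth function $\tau$, with $\tau(\gamma'(0))=T$, such that
\[
df(w)=\Phi^{\tau(w)}w\qquad\text{for all $w\in SM'$ near }\gamma'(0).
\]
A chord $\gamma:[0,\ell]\to M$ {\bf ends in a period} if $\gamma|_{[s,\ell]}$ is a period for some $0<s<\ell$.
\end{definition}

Half of a great circle is an example, with $f$ the antipodal map. All magnetic geodesics that leave $\gamma(0)$ close to a period pass through $\gamma(T)$, so the ends of a period are conjugate of order $n-1$. Ending in a period is an open condition on chords, so it is ruled out by $\hat B$. The following theorem therefore contains the main theorem of \cite{HV}.

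\begin{theorem}\label{main}
Let $M_1$ be a non-trapping analytic magnetic system, and let $b=\dim H_1(M_1,\p M;\R)$. There is a set $\Gamma$ of at most $b$ chords with the following property. Every non-trapping analytic magnetic system $M_2$ with the same scattering data as $M_1$, and the same travel times on $\Gamma$, is equivalent to $M_1$.

One may take $\Gamma=\emptyset$ if $b=0$ (for instance if $M_1$ is a ball), if $\Omega_1=0$, or if no chord of $M_1$ ends in a period.
\end{theorem}

A ball with $b$ holes has $\dim H_1(M,\p M;\R)=b$, and on it the bound is attained.

\begin{theorem}\label{sharp}
For every even $n$ and every $b\geq1$ there is a non-trapping analytic magnetic system $M_1$ on the $n$-ball with $b$ holes such that, given any $b-1$ chords, some non-trapping analytic system not equivalent to $M_1$ has the same scattering data and the same travel times on those chords.
\end{theorem}

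Together these answer the question of \cite{HV}: condition $\hat B$ can be dropped when $\Omega=0$, but not in general. We do not know whether the bound is attained in every odd dimension. Nor do we know whether $M_2$ has to be assumed non-trapping when there is a magnetic field. Without one, no geometric assumption on $M_2$ is needed, and $M_1$ may have trapped geodesics.

\begin{theorem}\label{riem}
Two analytic Riemannian manifolds $M_1,M_2$ with the same scattering data are equivalent if either of the following holds.
\begin{itemize}
\item[(a)] Some vector of $N_0$ escapes from $M_1$, and $\ell_1=\ell_2$ on all chords.
\item[(b)] Over each component of $\p M$ some vector of $N_0$ escapes from $M_1$, and no complete geodesic $\R\to M_1$ contains a period.
\end{itemize}
\end{theorem}

The examples in \S\ref{necessity} show that neither the hypothesis on $N_0$ in (a) nor the one on periods in (b) can be omitted. Below, strict convexity means that the second fundamental form is positive definite.

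\begin{corollary}\label{cor}
An analytic Riemannian manifold that is non-trapping, or has strictly convex boundary, is determined up to equivalence by its scattering data among all analytic Riemannian manifolds.
\end{corollary}

In particular, the rigidity theorem of \cite{GGJ} holds with no assumption on the trapped set or on conjugate points.

We keep the three steps of \cite{HV}: the collar, the travel times and the interior. The first step replaces the eikonal equation of \cite{SU} by an involution attached to glancing rays, of the kind familiar from \cite{Me}.

\begin{theorem}\label{boundary}
Let two analytic systems have the same scattering data, and let $C$ be a component of $\p M$. Assume that both are non-trapping, or that both are Riemannian and some vector of $N_0$ over $C$ escapes from $M_1$. Then $\phi_0$ is a local equivalence near $C$.
\end{theorem}

The second step shows that the difference of the travel times is governed by a cohomology class.

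\begin{theorem}\label{times}
Let two analytic systems have the same scattering data, and let $\phi_0$ be a local equivalence near $\p M$.
\begin{itemize}
\item[(a)] If both are non-trapping, there is a closed $1$-form $\beta$ on $M_1$ with $\iota^*\beta=0$ such that, for every chord $\gamma$ of $M_1$,
\[
\operatorname{sign}\big(\ell_2(\gamma)-\ell_1(\gamma)\big)=\operatorname{sign}\int_\gamma\beta\ \in\{-1,0,1\}.
\]
If this sign is negative, then $\gamma$ ends in a period.
\item[(b)] If both are Riemannian and no complete geodesic of $M_1$ contains a period, then $\ell_1=\ell_2$.
\end{itemize}
\end{theorem}

Part (b) rests on comparing a geodesic with its reverse, an idea that Croke and Wen \cite{CW} used on surfaces without conjugate points. The last step is the following.

\begin{theorem}\label{extension}
Two analytic systems with the same scattering data and with $\ell_1=\ell_2$ are equivalent if either
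\begin{itemize}
\item[(a)] both are non-trapping and $\phi_0$ is a local equivalence near $\p M$, or
\item[(b)] both are Riemannian and $\phi_0$ is an isometry near one component of $\p M$.
\end{itemize}
\end{theorem}

Part (a) is essentially in \cite{V,HV}, and we include a short proof. Part (b) is what allows an arbitrary trapped set.

\section{Theorem \ref{boundary}: Recovery of the system near the boundary}

In Sections 2--4, $M_1$ and $M_2$ are analytic systems with the same scattering data.

\subsection{Contacts and first integrals}\label{contacts}
By the \emph{orbit} of $v\in SM$ we mean the maximal flow line through $v$ that stays in $SM$. Its points in $N$ are its \emph{contacts}. Since $r$ is analytic along flow lines, an orbit either lies in $N_0$ for all time or has isolated contacts. Escaping is an open condition, and the time needed to escape is locally bounded.

If $a\in N$ escapes, its forward orbit has finitely many distinct contacts $a=a_0,\dots,a_k$, in this order. They are exactly the vectors to which $\Sigma$ relates $a$, and $(a_j,a_l)\in\Sigma$ if and only if $j\leq l$. A vector $v\in N_+$ starts a chord if and only if it is related to just one other vector $S(v)$, and $S(v)\in N_-$. So the chords of $M_1$ and $M_2$ correspond.

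Suppose that $a$ escapes from $M_1$, and that either $a_k\in N_-$ or $\phi_0$ is a local equivalence. Then the orbit of $a$ in $M_2$ also reaches $a_k$ and leaves there. Hence $a$ escapes from $M_2$, with the same contacts in the same order.

\begin{lemma}\label{approx}
Let $a\in N$ escape from both systems, with contacts $a_0,\dots,a_k$. For each $j<k$ there are an $l>j$ and a sequence of chords that converges, in each system, to the orbit segment from $a_j$ to $a_l$.
\end{lemma}

\begin{proof}
Fix $t_0>0$ such that $\Phi_1^ta_j$ lies over the interior for $0<t\leq t_0$. Since $\dim N_0=2n-3$, the flow lines through $N_0$ fill a null set in $SM_1'$. Choose $w_p\to a_j$ outside this set and based outside $M_1$. Let $v_p$ be the last point of $N$ on the flow line of $w_p$ before time $t_0$. Then $v_p\to a_j$, and $v_p$ starts a chord whose length in $M_1$ is bounded away from $0$.

Since $a_j$ escapes, the lengths of these chords are bounded in both systems. Along a subsequence they converge in $M_1$ to the segment from $a_j$ to some $a_l$ with $l>j$. In $M_2$ they converge to a segment with the same initial and final vectors.
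\end{proof}

\begin{lemma}\label{integrals}
In the same situation, let $F_i$ be an analytic first integral of $X_i$ on a neighborhood in $SM_i'$ of the segment from $a_0$ to $a_k$. If $F_1=F_2$ on $N$ near $a_k$, then $F_1=F_2$ on $N$ near every $a_j$.
\end{lemma}

\begin{proof}
Use descending induction on $j$, and take $v_p\to a_j$ as above. For large $p$ and all $v\in N$ near $v_p$,
\[
F_1(v)=F_1(S(v))=F_2(S(v))=F_2(v).
\]
So the analytic function $F_1-F_2$ vanishes on an open subset of a fixed connected neighborhood of $a_j$ in $N$, and hence on all of it.
\end{proof}

The segment from $a_0$ to $a_k$ is an embedded arc. On a suitable neighborhood of it there is therefore an analytic submersion to $\R^{2n-2}$ whose fibers are arcs of flow lines. We call this a \emph{flow box map}.

\subsection{The glancing involution}
On $N_0$ put $\kappa=X\dot r$. The boundary is strictly convex in the direction $v$ when $\kappa(v)<0$, and strictly concave when $\kappa(v)>0$. At points of $N_0$ the field $X$ is tangent to $N$, and it is tangent to $N_0$ exactly where $\kappa=0$.

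Suppose $\kappa(v_0)\neq0$. For $v\in N$ near $v_0$, the function
\[
t\mapsto t^{-1}r(\Phi^tv)=\dot r(v)+\tfrac12\,t\,X\dot r(v)+O(t^2)
\]
has a unique small zero $s(v)$, which is analytic in $v$ and vanishes on $N_0$. Put $\cI(v)=\Phi^{s(v)}v$. A short flow line through $v$ meets $N$ exactly at $v$ and $\cI(v)$. The arc between them lies inside $M$ if $\kappa<0$ and outside if $\kappa>0$. At $v_0$ we have
\begin{equation}\label{dI}
ds(X)=-2,\qquad d\cI(X)=-X.
\end{equation}

\begin{lemma}\label{involution}
Let $O\subset N_0$ be a nonempty open set of vectors that escape from $M_1$. Assume that they also escape from $M_2$, or that both systems are Riemannian. Then there is $v_0\in O$ such that $\kappa_1(v_0)\kappa_2(v_0)>0$ and $\cI_1=\cI_2$ near $v_0$.
\end{lemma}

\begin{proof}
Each vector of $O$ is related to finitely many others. Hence neither $\kappa_i$ vanishes on an open subset of $O$, because $X_i$ would be tangent to $N_0$ there. Shrink $O$ so that each $\kappa_i$ has a constant nonzero sign on it.

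{\bf Case I}: $\kappa_1>0$ on $O$.

Let $\Delta$ be the zero set of $\kappa_1$ in those components of $N_0$ where $\kappa_1\not\equiv0$. It lies in countably many submanifolds of dimension $2n-4$, so its flow-out has dimension at most $2n-3$. The flow-out of $O$ has dimension $2n-2$. Hence some $v_0\in O$ has an orbit that misses $\Delta$.

The last contact $a_k\neq v_0$ of this orbit is in $N_-$, because $r$ changes sign there and a tangential crossing would belong to $\Delta$. It follows that $v_0$ escapes from $M_2$ through the same contacts, and that $\kappa_2(v_0)>0$.

Let $F_1$ be a flow box map along this segment in $M_1$. Both flows are transverse to $N$ at $a_k$, so there is a flow box map $F_2$ along the segment in $M_2$ that equals $F_1$ on $N$ near $a_k$. By Lemma \ref{integrals}, $F_1=F_2$ on $N$ near $v_0$. There the fibers of $F_i|_N$ are the sets $\{v,\cI_i(v)\}$, so $\cI_1=\cI_2$.

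{\bf Case II}: $\kappa_1<0$ on $O$.

Take any $v_0\in O$. It is related only to itself, and $S=\cI_1$ on $N_+$ near $v_0$. If $\kappa_2(v_0)<0$, then also $S=\cI_2$ there, and analyticity gives $\cI_1=\cI_2$.

Suppose that $\kappa_2(v_0)>0$. Then $v_0$ does not escape from $M_2$, since it would otherwise be related to a second vector. So both systems are Riemannian. The first variation formula gives $d\ell_i=S^*\lambda-\lambda$ on $N_+$ near $v_0$, and the restriction of $\lambda$ to $N$ depends only on $\iota^*g$. Thus $\ell_2=s_1+c$ there, with $c$ constant, and
\begin{equation}\label{return}
\Phi_2^{s_1(v)+c}v=\cI_1(v).
\end{equation}
By analyticity this holds for all $v\in N$ near $v_0$. In particular $\Phi_2^c$ fixes $N_0$ near $v_0$. It also preserves $X_2$, so its differential at $v_0$ is the identity on $TN=TN_0\oplus\R X_2$. Differentiating \eqref{return} along $X_1(v_0)$ and using \eqref{dI} gives $X_1-2X_2=-X_1$ at $v_0$. Hence $\kappa_1(v_0)=\kappa_2(v_0)$, a contradiction.
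\end{proof}

\subsection{Proof of Theorem \ref{boundary}}
We apply the comparison argument for convex boundaries \cite{LSU,DPSU,HV} on whichever side of $C$ the short arcs lie. Work in $C\times(-\epsilon,\epsilon)$ and put
\[
\eta_i=\int_0^r\Omega_i(\p_r,\cdot\,)\,dr.
\]
If $\zeta_0$ is a local primitive of $\iota^*\Omega$ on $C$, then $\zeta_i=\zeta_0+\eta_i$ is a local primitive of $\Omega_i$.

Suppose the theorem fails. By analyticity
\[
g_1-g_2=r^kq,\qquad \eta_1-\eta_2=r^k\eta
\]
for some $k\geq1$, where $q$ and $\eta$ have only tangential components and do not both vanish identically on $C$. The Lagrangians $L_i(v)=|v|_{g_i}-\zeta_i(v)$ satisfy
\[
L_1-L_2=r^kQ,\qquad Q(v)=\frac{q(v,v)}{|v|_{g_1}+|v|_{g_2}}-\eta(v).
\]
Separating even and odd parts, we see that $Q\not\equiv0$ on some component of $N_0$ over $C$. In the Riemannian case $Q$ is even, so this holds on every such component. In either case there is a set $O$ as in Lemma \ref{involution} on which $Q\neq0$. Let $v_0$ be given by that lemma, and choose $\zeta_0$ to vanish at $\pi(v_0)$.

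Near $\pi(v_0)$, $L_i$ is a Finsler metric whose geodesics are, up to parametrization, the magnetic geodesics of $M_i'$. Short magnetic geodesics therefore minimize $\int L_i$ among nearby curves with the same ends.

Take $v\in N$ near $v_0$, on the side of $N_0$ where $s_1,s_2>0$. Let $\gamma_i$ be the short arc from $v$ to $\cI(v)$ in $M_i'$, and put $A_i(v)=\int_{\gamma_i}L_i$. The first variation formula gives
\[
dA_i=\cI^*\vartheta-\vartheta,\qquad \vartheta=(\lambda-\pi^*\zeta_0)|_N.
\]
Since $A_i\to0$ at $N_0$, we get $A_1=A_2$.

The two arcs lie on the same side of $C$, and their velocities are close to $v_0$. So $r^kQ$ has one and the same strict sign on both, away from their ends. Exchanging indices if necessary, we obtain
\[
A_1=\int_{\gamma_1}L_1>\int_{\gamma_1}L_2\geq\int_{\gamma_2}L_2=A_2,
\]
a contradiction. \qed

\section{Theorem \ref{times}: Recovery of the travel times}

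\subsection{Continuation of local equivalences}
Let $Z$ be the set of germs of local equivalences from $M_1'$ to $M_2'$, with the sheaf topology, and let $p_i:Z\to M_i'$ be the source and target maps. Local equivalences are analytic, so $Z$ is Hausdorff. The $p_i$ are local diffeomorphisms, and they induce the same metric and magnetic field on $Z$. Put
\[
Z_0=p_1^{-1}(M_1)\cap p_2^{-1}(M_2).
\]
Spaces of germs were used for the analytic Calder\'on problem in \cite{LU}. The next lemma is classical and goes back to Myers \cite{My}. It holds for any two analytic systems, equal or not.

\begin{lemma}\label{myers}
There is $\rho>0$ such that every $z\in Z_0$ extends to a local equivalence between the balls of radius $\rho$ about $p_1(z)$ and $p_2(z)$. The $1$-jets of the elements of $Z_0$ form a compact set.
\end{lemma}

\begin{proof}
Take $\rho$ smaller than the injectivity radius of $M_i'$ at all points of $M_i$, for $i=1,2$. With the Riemannian exponential maps, $\exp_{p_2(z)}\circ\, dz\circ\exp_{p_1(z)}^{-1}$ is an analytic diffeomorphism between the two balls. Its germ is $z$, so it is a local equivalence. This property passes to limits of $1$-jets.
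\end{proof}

Let $z\in Z_0$, and let $v$ be a unit vector at $p_1(z)$. As long as the flow lines of $v$ and $dz(v)$ stay in $SM_1$ and $SM_2$, the lemma continues $z$ along them to germs $z_t\in Z_0$ with
\begin{equation}\label{continue}
dz_t\circ\Phi_1^t=\Phi_2^t\circ dz\qquad\text{near }v.
\end{equation}
The curve $z_t$ is a magnetic geodesic of $Z$, so it depends continuously on $(z,v,t)$.

\subsection{Corresponding segments}
For the rest of this section $\phi_0$ is a local equivalence, and we identify $V_1$ with $V_2$. Let $\cU\subset SM_1$ be the open set of vectors whose orbits leave $M_1$ in both time directions. Define
\begin{align*}
\cC&=\{(v,t)\in\cU\times\R:\ \Phi_1^tv\text{ is a contact of the orbit of }v\},\\
\cS&=\{(a,t)\in\cC:\ a\in N\}.
\end{align*}
Here the flow line is required to stay in $SM_1$ between times $0$ and $t$. The projection $\cC\to\cU$ is surjective and proper, with finite fibers.

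An element $\sigma=(a,t_1)$ of $\cS$ is a segment from one contact $a$ to another contact $a'$, possibly run backwards. By \S\ref{contacts}, the orbit of $a$ in $M_2$ has the same contacts in the same order. Let $t_2$ be the time at which it passes $a'$, and put $\delta(\sigma)=t_2-t_1$.

\begin{lemma}\label{compare}
Let $\sigma=(a,t_1)\in\cS$.
\begin{itemize}
\item[(i)] There is an analytic function $\theta$, with $\theta(a)=t_2$, such that
\[
\Phi_1^{t_1}v=\Phi_2^{\theta(v)}v\qquad\text{for all }v\in SV\text{ near }a.
\]
The function $\delta$ is continuous on $\cS$. In the Riemannian case it is locally constant.
\item[(ii)] If $t_1>0$ and $\delta(\sigma)\neq0$, then the final piece of length $|\delta(\sigma)|$ of the longer of the two segments is a period.
\item[(iii)] If $\delta(\sigma)=0$, the continuation of $\phi_0$ along $\sigma$ is again a germ of $\phi_0$.
\end{itemize}
\end{lemma}

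\begin{proof}
(i) Choose flow box maps $F_1,F_2$ along the two whole orbits that agree near the last contact. By Lemma \ref{integrals} they agree on $N$ near every contact. They then agree on the flow-out of $N_+$ there, which is open, and so on a full neighborhood of every contact. Hence
\[
F_2(\Phi_1^{t_1}v)=F_1(\Phi_1^{t_1}v)=F_1(v)=F_2(v),
\]
which gives $\theta$.

If $(\tilde a,\tilde t)\in\cS$ is near $\sigma$, the orbit of $\tilde a$ in $M_2$ stays in the flow box, and so $\delta(\tilde a,\tilde t)=\theta(\tilde a)-t_1$. In the Riemannian case $\Phi_1^{t_1}$ preserves $\lambda$, while $v\mapsto\Phi_2^{\theta(v)}v$ pulls it back to $\lambda+d\theta$. Thus $\theta$ is constant.

(ii), (iii) By symmetry we may assume $0\leq t_1\leq t_2$. Let $\psi$ be the continuation of $\phi_0$ along $\sigma$, and put $f=\phi_0\circ\psi^{-1}$. For $w=\Phi_2^{t_1}v$ with $v$ near $a$, \eqref{continue} and (i) give
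\[
df(w)=\Phi_1^{t_1}v=\Phi_2^{\tau(w)}w,\qquad \tau(w)=\theta(v)-t_1.
\]
If $t_1<t_2$, this is (ii). If $t_1=t_2$, then $f$ fixes $y=\pi(a')$. For $w\in S_yM$ near $a'$, the magnetic geodesic of $w$ is back at $y$ at the small time $\tau(w)$, so $\tau(w)=0$. Hence $df_y$ is the identity, and so is $f$.
\end{proof}

\subsection{Cocycles}
Call $m:\cS\to\R$ a \emph{cocycle} if it is locally constant, additive under concatenation of segments, and zero on all segments outside some compact union of orbits $K\subset\cU$. The last requirement is automatic if $M_1$ is non-trapping.

\begin{lemma}\label{cocycle}
For every cocycle $m$ there is a smooth closed $1$-form $\beta$ on $M_1$, with $\iota^*\beta=0$, such that $m(\sigma)=\int_\sigma\pi^*\beta$ for all $\sigma\in\cS$.
\end{lemma}

\begin{proof}
A \emph{potential} over an open set $O\subset SM_1$ is a locally constant function $u$ on the part of $\cC$ above $O$ such that
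\[
u(v,t')-u(v,t)=m(\Phi_1^tv,\,t'-t).
\]
Over $O_0=SM_1\setminus K$ we have the potential $u_0=0$. Potentials also exist near every $v_0\in\cU$. Indeed, let $\tau_0<\dots<\tau_k$ be the contact times of $v_0$. By properness, if $(v,t)\in\cC$ and $v$ is near $v_0$, then $t$ is near exactly one $\tau_j$. Put $u(v,t)=m(\Phi_1^{\tau_0}v_0,\tau_j-\tau_0)$. This is a potential because $m$ is additive and locally constant.

The difference of two potentials depends on $v$ alone. It is a locally constant function of $v$, since $\cC\to\cU$ is a proper surjection.

Cover $K$ by finitely many open sets $O_j\subset\cU$, $j\geq1$, carrying potentials $u_j$. Let $(\chi_j)_{j\geq0}$ be a partition of unity on $SM_1$ subordinate to $(O_j)_{j\geq0}$. Set
\[
\alpha_v=\sum_ju_j(v,t)\,d\chi_j\quad(v\in\cU),\qquad
w(a)=\sum_j\chi_j(a)\,u_j(a,0)\quad(a\in N\cap\cU),
\]
and extend both by zero outside $\cU$. Since $\sum d\chi_j=0$, we have $\alpha=\sum_j(u_j-u_l)\,d\chi_j$ on $O_l\cap\cU$. So $\alpha$ is independent of $t$, smooth and closed, and its restriction to $N$ is $dw$.

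Along a segment $\sigma$ from $a$ to $a'$, the function
\[
s\mapsto\sum_j\chi_j(\Phi_1^sa)\,u_j(\Phi_1^sa,-s)
\]
has derivative $\alpha(X_1)$ and runs from $w(a)$ to $w(a')-m(\sigma)$. Extend $w$ smoothly to $SM_1$ and put $\alpha'=dw-\alpha$. This closed form restricts to zero on $N$, and $\int_\sigma\alpha'=m(\sigma)$.

The form $\alpha'$ is exact on every fiber of $\pi$. For $n\geq3$ this is because the fibers are simply connected. For $n=2$ it is because each fiber is homotopic to a fiber in $N$. Let $h$ be the fiberwise primitive with mean zero on each fiber, so that $h=0$ on $N$. The form $\alpha'-dh$ is closed and annihilates vertical vectors. It therefore equals $\pi^*\beta$, and $\beta$ has the stated properties.
\end{proof}

\subsection{Proof of Theorem \ref{times}(a)}
With a magnetic field, $\delta$ need not be locally constant, so we replace it by a Maslov index. We use the following facts \cite{Ar,RS}. A loop $\Lambda(s)$ of Lagrangian subspaces of a symplectic vector space has an integer index. The index is additive, and invariant under free homotopies and linear symplectic isomorphisms. Call a piecewise smooth path \emph{positive} if $\omega(\xi,\dot\xi)>0$ for all nonvanishing local sections $\xi(s)\in\Lambda(s)$. The index of a positive loop is $\sum_s\dim(\Lambda(s)\cap\Lambda)$, for any fixed Lagrangian $\Lambda$. Choosing $\Lambda$ on the loop shows that this index is positive.

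The bundle $\cH=T(SM')/\R X$ is symplectic for $\omega$, and the vertical vectors define a Lagrangian subbundle $\cV$. For $\sigma=(a,t_1)\in\cS$, consider the two paths in $\cH_a$ given by
\[
\Lambda_i(s)=d\Phi_i^{-s}\big(\cV_{\Phi_i^sa}\big),\qquad s\text{ from }0\text{ to }t_i.
\]
They are positive for increasing $s$. Indeed, a vertical vector field $\xi$, whose value at $v$ corresponds to $w\perp v$, satisfies $d\pi[X,\xi]=-w$, and so $\omega(\xi,[X,\xi])=|w|^2$.

By Lemma \ref{compare}(i), $d\Phi_1^{t_1}=d\Phi_2^{t_2}$ on $\cH_a$. Hence the two paths have the same ends. Let $m(\sigma)$ be the index of the loop formed by $\Lambda_2$ and the reverse of $\Lambda_1$. This loop depends continuously on $\sigma$, so $m$ is locally constant. The loop of a concatenation is homologous to the first loop plus the image of the second under $d\Phi_1^{-t_1}$, so $m$ is additive. Thus $m$ is a cocycle, and Lemma \ref{cocycle} provides $\beta$.

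Let $t_1>0$. Local equivalences preserve $\cV$, so \eqref{continue} gives $\Lambda_1(s)=\Lambda_2(s)$ for $0\leq s\leq\min(t_1,t_2)$. If $t_1=t_2$, the loop is contractible. If $t_1<t_2$, it is homotopic to the positive loop $\Lambda_2|_{[t_1,t_2]}$. If $t_1>t_2$, it is homotopic to the reverse of the positive loop $\Lambda_1|_{[t_2,t_1]}$. So $m$ and $\delta$ have the same sign. The last assertion of (a) is Lemma \ref{compare}(ii). \qed

\subsection{Proof of Theorem \ref{times}(b)}
If $M_1$ is non-trapping, then $\delta$ is a cocycle. Reversing a geodesic preserves $\delta$ and changes the sign of $\int\beta$, so $\delta=0$ by Lemma \ref{cocycle}. In general we first have to cut $\delta$ off away from the trapped geodesics.

For a period of a Riemannian manifold the function $\tau$ is constant, because $df$ preserves $\lambda$. Hence nearby segments in $M$ of the same length are also periods, and so is the reversed segment.

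\begin{lemma}\label{periods}
If periods of lengths $T_j$ in an analytic Riemannian manifold converge to a geodesic segment, then $T_j$ is eventually constant and the limit is a period.
\end{lemma}

\begin{proof}
Let $v$ be the limit of the initial vectors, and let $f_j$ be the isometries. By Lemma \ref{myers}, for large $j$ both $df_j$ and $\Phi^{T_j}$ are defined on a fixed connected neighborhood of $v$. They agree there by analyticity. So the geodesics leaving $\pi(v)$ in directions near $v$ all meet at each of the times $T_j$. Distinct geodesics cannot meet twice in an arbitrarily short time, and the lemma follows.
\end{proof}

Suppose $\delta\not\equiv0$. By Lemma \ref{compare}(ii), each nonzero value of $|\delta|$ is the length of a period in $M_1$ or $M_2$. By Lemma \ref{periods} and compactness there is a least such value $T$.

Let $P\subset SM_1\sqcup SM_2$ be the set of vectors that some local isometry carries to a velocity vector of a period of length $T$ in $M_1$ or $M_2$. It is compact by Lemmas \ref{myers} and \ref{periods}. It is invariant under $v\mapsto-v$, and it meets the two copies of $N$ in the same set.

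We claim that $P$ is a union of orbits, and that every segment of length $T$ in $P$ is a period. Let the germ $z$ carry $v$ to $\Phi^sw$, where $0\leq s\leq T$ and $w$ starts a period of length $T$ with isometry $f$. Continue $z$ along the orbit of $v$, composing with $f^{-1}$ whenever the image reaches the end of the period. This shows that the forward orbit lies in $P$, and reversal gives the backward orbit. If the orbit lasts for time $T$, we arrive at a germ $z'$ with
\[
dz'\circ\Phi^T=\Phi^s\circ df^{-1}\circ\Phi^{T-s}\circ dz=dz\qquad\text{near }v.
\]
So $\Phi^T$ is the differential of $(z')^{-1}\circ z$ near $v$, which proves the claim.

Put $K=P\cap SM_1$. If an orbit in $K$ were infinite in one direction, then by compactness $K$ would contain a complete geodesic, and that geodesic would contain a period. Hence $K\subset\cU$.

Define $m=\delta$ on segments in $K$, and $m=0$ on all others. This function is additive. It is locally constant near segments outside the closed set $K$, and near those with $\delta=0$. Now let $\sigma$ lie in $K$ with $\delta(\sigma)\neq0$; exchanging its ends, we may assume $t_1>0$. Since $|\delta(\sigma)|\geq T$, the longer of its two segments has length greater than $T$. By the claim it begins with a period of length $T$. The same is then true for nearby elements of $\cS$, which therefore lie in $K$. So $m$ is a cocycle.

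Reversing a geodesic leaves $m$ unchanged, whereas by Lemma \ref{cocycle} it changes the sign of $m$. Therefore $m=0$. But a segment with $|\delta|=T$ lies in $K$ by Lemma \ref{compare}(ii), so $m\neq0$ on it. This contradiction shows that $\delta\equiv0$. \qed

\section{Theorem \ref{extension}: Construction of the equivalence}

\subsection{The non-trapping case}
Here $\cU=SM_1$. Since $\ell_1=\ell_2$, Lemma \ref{approx} joins each contact of an orbit, other than the last, to a later one by a segment with $\delta=0$. By additivity $\delta=0$ on $\cS$. So corresponding orbits are parametrized by the same interval.

For $(v,t)\in\cC$, continue $\phi_0$ from the contact $\Phi_1^tv$ along the orbit to $v$. The resulting germ depends continuously on $(v,t)$, and by Lemma \ref{compare}(iii) it does not depend on $t$. As $\cC\to SM_1$ is a proper surjection, we obtain a continuous map $z:SM_1\to Z_0$ with $p_1\circ z=\pi$. The fibers of $\pi$ are connected and those of $p_1$ are discrete, so $z(v)$ depends only on $\pi(v)$.

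Thus $p_2\circ z$ defines a map $\phi:M_1\to M_2$ that is a local equivalence near each point and equals $\phi_0$ near $\p M$. Exchanging the two systems gives a similar map $\psi:M_2\to M_1$. Both compositions are analytic and equal the identity near $\p M$. Hence $\psi=\phi^{-1}$. \qed

\subsection{The Riemannian case}
Let $E\subset Z_0$ be the closed set of germs whose source or target lies on the boundary. Let $G\subset E$ consist of the germs of $\phi_0$ at the points of those components of $\p M$ near which $\phi_0$ is an isometry. The set $G$ is nonempty, compact and open in $E$. Near $G$, the set $Z_0$ is a manifold with boundary $G$.

Let $W$ be the set of points joined to $G$ by rectifiable paths in $Z_0$. By Lemma \ref{myers}, closed balls of radius $\rho/2$ in $Z$ about points of $Z_0$ are compact. By induction on the length, in steps of $\rho/4$, the paths in $Z_0$ of bounded length that start on $G$ stay in a compact set.

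We claim that $W\cap E=G$. If not, the Arzel\`a--Ascoli theorem gives a shortest path $c:[0,L]\to Z_0$ from $G$ to the closed set $E\setminus G$, parametrized by arc length, with $L>0$. It meets $E$ only at its ends, so it is a geodesic of $Z$. It starts orthogonally to $G$.

By symmetry we may assume that $p_1(c(L))\in\p M$. Then $c$ ends orthogonally to the hypersurface $p_1^{-1}(\p M)$. Otherwise a shortcut to this hypersurface, stopped at its first point in $E$, would give a shorter path. Hence $p_1\circ c$ is a chord of $M_1$.

Let $\psi$ be the germ $c(L)$, which is the continuation of $\phi_0$ along this chord. For $v\in N_+$ near its initial vector, \eqref{continue} and the equality of the travel times give
\[
d\psi(S(v))=d\psi\big(\Phi_1^{\ell(v)}v\big)=\Phi_2^{\ell(v)}v=S(v).
\]
These vectors $S(v)$ fill an open subset of $N_-$. So $\psi$ fixes $\p M$ near $p_1(c(L))$ and preserves the inward side. Being an isometry, it is a germ of $\phi_0$. By analyticity $\phi_0$ is then an isometry near this whole component of $\p M$. Thus $c(L)\in G$, a contradiction, and the claim is proved.

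It follows that $W$ is a complete Riemannian manifold with boundary $G$, and that each $p_i:W\to M_i$ is a local isometry of manifolds with boundary. Paths therefore lift, and $p_i$ is a covering. By the claim, a point of $p_i(G)$ has only one preimage. So each $p_i$ is an isometry, $p_i(G)=\p M$, and $p_2\circ p_1^{-1}$ is the required equivalence. \qed

\subsection{Proofs of the rigidity statements}

\begin{proof}[Proof of Theorem \ref{riem}]
Part (a) follows from Theorems \ref{boundary} and \ref{extension}(b). Part (b) follows from Theorems \ref{boundary}, \ref{times}(b) and \ref{extension}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{boundary}, \ref{times}(a) and \ref{extension}(a), it is enough to show that $\int_\gamma\beta=0$ for every chord $\gamma$. This integral depends linearly on the class of $\gamma$ in $H_1(M_1,\p M;\R)$. Choose $\Gamma$ so that its classes form a basis of the span of the classes of all chords. If $\ell_1=\ell_2$ on $\Gamma$, the integral vanishes on $\Gamma$, and hence on all chords.

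If $\Omega_1=0$, then $\Omega_2$ vanishes near $\p M$ by Theorem \ref{boundary}, and so everywhere. Theorem \ref{riem}(b) then applies.

Suppose finally that no chord of $M_1$ ends in a period. Then $\int_\gamma\beta\geq0$ for all chords. Almost every vector of $SM_1$ is tangent to a chord, so Santal\'o's formula gives
\[
\int_{N_+}\Big(\int_{\gamma_v}\beta\Big)\,\dot r(v)\,dv=\int_{SM_1}\beta(v)\,dv=0.
\]
Here $\gamma_v$ is the chord that starts at $v$, and the last integral vanishes because $\beta(v)$ is odd in $v$. The inner integral is continuous on the open set of initial vectors of chords, so it vanishes identically.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We check the hypotheses of Theorem \ref{riem}(b). They are clear in the non-trapping case. If $\p M$ is strictly convex in $M_1$, then every vector of $N_0$ escapes, and a geodesic in $M_1$ can touch $\p M$ only at its ends.

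Suppose that a complete geodesic contains a period of length $T$ from $x$ to $y$. Both points are interior, so every geodesic segment in $M_1$ joining them lies in the interior. Consider the vectors $w\in S_xM_1$ whose geodesic stays in $M_1$ up to time $T$ and for which $\exp_x(Tw')=y$ for all unit vectors $w'$ near $w$. They form a nonempty open set, which is closed by analyticity. So it is all of $S_xM_1$. A shortest geodesic from $x$ to $\p M$ is then longer than $T$ and has a conjugate point at time $T$, which is impossible.
\end{proof}

\section{Theorem \ref{sharp}: Necessity of the hypotheses}

\subsection{Moving an obstacle along a drift}
We use the classical drift of a charge in crossed electric and magnetic fields. On $\R^n=\mathbb{C}^{n/2}$ put $\be=(1,0,\dots,0)$ and $x=\operatorname{Re}z_1$. On the half-space $x>0$ let
\[
g=2x\,|dz|^2,\qquad \Omega(v,w)=\langle iv,w\rangle,
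\]
where the norm and inner product are Euclidean. The Euler--Lagrange equation for magnetic geodesics, in an arbitrary parametrization, is
\[
\frac{d}{dt}\Big(\sqrt{2x}\,\frac{\dot z}{|\dot z|}\Big)=\frac{|\dot z|}{\sqrt{2x}}\,\be+i\dot z.
\]
Parametrize so that $|\dot z|^2=2x$. The equation becomes $\ddot z=\be+i\dot z$, which conserves $|\dot z|^2-2x$. Its solutions are
\[
\dot z(t)=i\be+e^{it}u,\qquad z(t)=z(0)+it\be-i(e^{it}-1)u,\qquad u\in\mathbb{C}^{n/2}.
\]
The translation $f(z)=z+2\pi i\be$ preserves $g$ and $\Omega$, and every solution satisfies
\begin{equation}\label{drift}
z(t+2\pi)=f(z(t)).
\end{equation}

Let $R$ be large, depending on $b$. Let $U$ be the closed Euclidean ball of radius $R/2$ about $R\be$. For $1\leq j\leq b$, let $D_j$ be the open Euclidean unit ball about $(R+\frac{jR}{4b})\be$. Put
\[
M_1=U\setminus(D_1\cup\dots\cup D_b).
\]

A magnetic geodesic that meets $U$ has $R\leq|\dot z|^2\leq3R$ at some time, so $1<|u|\leq2\sqrt R$. Then $2x=|\dot z|^2\geq(|u|-1)^2$ for all time, and the curve stays in the half-space. Moreover
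\[
|z(t)-z(0)-it\be|\leq4\sqrt R.
\]
This has three consequences when $R$ is large.
\begin{itemize}
\item[(i)] The curve leaves $U$ in both time directions.
\item[(ii)] It meets at most one $\overline D_j$, since $x$ varies by at most $4\sqrt R$ along it.
\item[(iii)] If $z(0)\in\overline D_j$, then all its visits to $\overline D_j$ and $f(\overline D_j)$ occur for $|t|<5\sqrt R$. Throughout this interval it is within $9\sqrt R$ of $z(0)$, and so in the interior of $U$.
\end{itemize}

Given $b-1$ chords, (ii) lets us choose $j$ so that none of them has an end on $\p D_j$. Let $M_2$ be obtained from $M_1$ by replacing the hole $D_j$ with $f(D_j)$. Identify the two boundaries by $f$ on $\p D_j$ and by the identity elsewhere. This preserves $\iota^*g$ and $\iota^*\Omega$. Both systems are analytic, and they are non-trapping by (i).

Follow any magnetic geodesic that meets $U$ for all time, and list in order the velocity vectors at which it meets $\p M_1$. By \eqref{drift}, it meets $\p f(D_j)$ in the images under $df$ of the vectors at which it meets $\p D_j$, each one a time $2\pi$ later. By (ii) and (iii), this delay carries none of them past a contact with another boundary component. So the lists for $M_1$ and $M_2$ agree under our identification. Whether the curve runs inside the manifold between two consecutive contacts is decided by its germ at the first of them, so this agrees too. The two systems therefore have the same scattering relation. A chord with no end on $\p D_j$ is the same curve in both, so the given chords have the same travel times.

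An equivalence $M_1\to M_2$ would fix $\p U$ pointwise. It would then be the identity near $\p U$, and by analyticity everywhere. But it must equal $f$ on $\p D_j$. So there is no equivalence, and Theorem \ref{sharp} is proved. \qed

\subsection{About the hypotheses of Theorem \ref{riem}}\label{necessity}
The first example is an analytic version of the surfaces of revolution in \cite{C,CK}. On $[0,\pi]\times S^1$ let
\[
g_s=(1+s\cos x)^2dx^2+h(x)^2dy^2,\qquad h=1+\sin x,\quad |s|<1.
\]
A geodesic that enters through one boundary circle, or is tangent to it, has Clairaut constant $|c|\leq1$. It reaches the other circle after a time, and with a change in $y$, equal to
\[
\int_0^\pi\frac{(1+s\cos x)\,h}{\sqrt{h^2-c^2}}\,dx
\qquad\text{and}\qquad
\int_0^\pi\frac{(1+s\cos x)\,c}{h\sqrt{h^2-c^2}}\,dx.
\]
The substitution $x\mapsto\pi-x$ shows that neither integral depends on $s$. So all the $g_s$ have the same scattering data and travel times. They are pairwise inequivalent, since the geodesic curvature of the circle $x=0$ has absolute value $1/(1+s)$. Here no vector of $N_0$ escapes, so that hypothesis cannot be dropped from Theorem \ref{riem}(a).

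The second example is taken from \cite{HV}. Let $D\subset S^2$ be an open disc with analytic boundary, whose closure lies in an open hemisphere and whose complement has a strictly convex boundary point. Some vector of $N_0$ then escapes from $S^2\setminus D$. Each great circle meets $\overline D$ within an open half circle, so its contacts have the same cyclic order as those of the corresponding projective line. Hence $S^2\setminus D$ and $\R P^2\setminus D$ have the same scattering data, although one is a disc and the other a M\"obius band. So the hypothesis on periods cannot be dropped from Theorem \ref{riem}(b).

\end{document}
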